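\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Diffeomorphism groups of rational surfaces]{Infinitely generated higher homotopy groups of diffeomorphism groups of rational surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The diffeomorphism group of a closed simply-connected manifold of even dimension at least $6$ has finitely generated homotopy groups. Ruberman showed that this fails for $\pi_0$ in dimension $4$. Later Baraglia, Lin and Auckly--Ruberman found failures in higher degrees, each time in finitely many degrees and on manifolds with large $b_2$. In this paper we show that if $X$ is $S^2 \times S^2$ or $\mathbb{CP}^2 \# n\overline{\mathbb{CP}^2}$ with $n \ge 2$, then infinitely many homotopy groups of $Diff(X)$ are not finitely generated. The same holds for the spaces of positive scalar curvature metrics, of symplectic forms and of embedded spheres on $S^2 \times S^2$. The homotopy classes are detected by a families Seiberg--Witten invariant valued in framed cobordism. They are constructed by surgery along families of circles in symplectic $4$-manifolds with $b_1 = 2$.
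\end{abstract}

\maketitle

\section{Introduction}

For a closed, oriented, smooth manifold $X$, let $Diff(X)$ denote the group of orientation preserving diffeomorphisms. If $X$ is simply-connected and of even dimension at least $6$, then all homotopy groups of $Diff(X)$ are finitely generated \cite{bkk}. A basic problem in dimension $4$ is to find out how far this finiteness fails, and for which manifolds.

Ruberman \cite{rub} gave the first simply-connected $4$-manifolds whose Torelli groups are not finitely generated. Baraglia \cite{barm} and Konno \cite{kon} did the same for the mapping class group $\pi_0(Diff(X))$. These examples have even $b_+$. Baraglia \cite{bar} recently obtained examples with $b_+ \equiv 3 \pmod 4$ by using the cobordism class of the families moduli space. In positive degrees, $\pi_1(Diff(X))$ has infinite rank for $K3$ \cite{bark} and for other complex surfaces \cite{lin}. Auckly and Ruberman \cite{ar} found infinite rank summands in a given degree or finite range of degrees, on a manifold depending on that range. All of these manifolds have large $b_2$. For small manifolds there are non-vanishing results, notably those of Watanabe \cite{wat} and Kang--Park--Taniguchi \cite{kpt} for $S^4$, but the invariants involved take values in a finitely generated group in each degree.

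The aim of this paper is to show that finiteness fails in infinitely many degrees at once, and that this already happens for the simplest manifolds with $b_+ = 1$. Call an integer $k \ge 1$ {\em admissible} if the stabilisation map $\pi_{k+1}(S^2) \to \pi^s_{k-1}$ is non-zero. Our main results are as follows.

\begin{theorem}\label{thm:main}
Let $X$ be one of:
\begin{itemize}
\item[(1)] $S^2 \times S^2$, or
\item[(2)] $\mathbb{CP}^2 \# n \overline{\mathbb{CP}^2}$, $n \ge 2$.
\end{itemize}
Then $\pi_k(Diff(X))$ is not finitely generated for any admissible $k$. In particular, this is the case for $k = 1,2$ and for all $k \equiv 3,4 \pmod 8$.
\end{theorem}

The classes that we construct survive in several spaces on which $Diff(X)$ acts.

\begin{theorem}\label{thm:spaces}
Let $k \ge 2$ be admissible and let $\mathcal{S}$ be one of:
\begin{itemize}
\item[(1)] any path component of the space of positive scalar curvature metrics on $S^2 \times S^2$,
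\item[(2)] the space of symplectic forms on $S^2 \times S^2$ isotopic to the product form whose factors have equal area, or
\item[(3)] the space of smooth embeddings $S^2 \to S^2 \times S^2$ isotopic to the inclusion of a factor.
\end{itemize}
Then $\pi_k(\mathcal{S})$ is not finitely generated.
\end{theorem}

Theorem \ref{thm:main} covers every rational surface except $\mathbb{CP}^2$ and $\mathbb{CP}^2 \# \overline{\mathbb{CP}^2}$, about which we prove nothing. We also leave open whether our classes vanish in the homeomorphism group, and whether $S^2 \times S^2$ has an exotic diffeomorphism.

We now outline the proof. Non-zero families invariants are usually obtained by starting from a manifold $Z$ with a non-zero Seiberg--Witten invariant and forming connected sums with $S^2 \times S^2$. This increases $b_+$, so it is of no use to us. Instead we take $Z = S^1 \times Y$, where $Y$ is zero surgery on a fibred knot, and do surgery on two circles generating $H_1(Z)$. This leaves the intersection form unchanged. Each surgery cuts down the moduli space by a condition on the holonomy around the circle, so each requires one parameter. For the first circle, the parameter comes from a symmetry of $Z$ that reverses the circle. This is modelled on the M\"obius band argument of \cite{bk,bar}. For the second circle, it comes from dragging the circle across a $2$-sphere. The result is a bundle over a surface, which we show to be cobordant to a bundle over $S^2$. Finally we pull back under maps $S^{k+1} \to S^2$. Our Dirac operators have index zero, so the moduli spaces are stably framed in every dimension, and as in \cite{bar} we take their framed cobordism classes. The use of periodic families in the stable stems to reach infinitely many degrees follows Crowley--Schick \cite{cs}.

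\subsection{Structure of the paper}
Section \ref{sec:inv} sets up the invariants and proves a formula for surgery along a family of circles. In Section \ref{sec:first} we carry out the first surgery and obtain diffeomorphisms of $X \# (S^1 \times S^3)$. In Section \ref{sec:second} we carry out the second and obtain bundles over $S^2$. The main theorems are proved in Section \ref{sec:main}.

\section{Families invariants with $b_+ = 1$}\label{sec:inv}

\subsection{The mod $2$ invariant}

Let $Z$ be a closed, connected, oriented $4$-manifold with $b_+(Z) = 1$ and torsion-free homology. We identify $H_2(Z)$ with $H^2(Z)$. A spin$^c$-structure $\mathfrak{s}$ is determined by its first Chern class $c(\mathfrak{s})$, and its moduli space has expected dimension
\[
d(\mathfrak{s}) = \frac{c(\mathfrak{s})^2 - \sigma(Z)}{4} + b_1(Z) - 2.
\]
Fix a component of $\{ x \in H^2(Z;\mathbb{R}) \mid x^2 > 0 \}$, called the forward cone. For a metric $g$, let $\omega_g$ be the self-dual harmonic form of norm $1$ in the forward cone. A {\em parameter} is a pair $(g,\nu)$, where $\nu$ is a self-dual $2$-form. The Seiberg--Witten equations are
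\[
D_A \phi = 0, \qquad F_A^+ + i\nu = q(\phi),
\]
where $F_A$ is the curvature of the determinant line and $q$ is the usual quadratic map. The parameter is {\em positive} if
\[
\int_Z \nu \wedge \omega_g > 2\pi\, c(\mathfrak{s}) \cdot [\omega_g].
\]
Positive parameters form a contractible space and admit no reducible solutions. If $Z$ is symplectic with symplectic class in the forward cone, then Taubes' theorem \cite{tau} says that the canonical spin$^c$-structure, for which $c(\mathfrak{s}) = -K_Z$, has invariant $\pm 1$ in this chamber.

By a {\em family} we mean a smooth bundle $E \to B$ with fibre $Z$ and compact base, whose monodromy preserves orientation and acts trivially on $H^2(Z)$. Locally over $B$, $\mathfrak{s}$ extends to the vertical tangent bundle, uniquely up to isomorphism. So a fibrewise parameter has a well-defined moduli space $\mathcal{M}$. If $B$ is closed and the parameter is positive and generic, then $\mathcal{M}$ is a closed manifold of dimension $d(\mathfrak{s}) + \dim B$, see \cite{ll}. When this dimension is zero we set
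\[
SW(E,\mathfrak{s}) = \# \mathcal{M} \in \mathbb{Z}_2.
\]
This is an invariant of the cobordism class of the family. In particular, if $d(\mathfrak{s}) = -1$ and $E(f)$ denotes the mapping torus of $f$, then $SW(E(f),\mathfrak{s})$ is additive in $f$.

From now on we fix $n \ge 0$ and set
\[
X = (S^2 \times S^2) \# n\overline{\mathbb{CP}^2}, \qquad M = X \# (S^1 \times S^3).
\]
These $X$ are exactly the manifolds of Theorem \ref{thm:main}. Let $F, T$ be the classes of $S^2 \times \{pt\}$ and $\{pt\} \times S^2$, and let $e_1, \dots , e_n$ be the exceptional classes. The forward cone is the one containing $F+T$. For $j \ge 1$, define spin$^c$-structures $\mathfrak{s}_j$ on $X$ and on $M$ by
\begin{equation}\label{equ:sj}
c(\mathfrak{s}_j) = -(8j-2)T - e_1 - \dots - e_n.
\end{equation}
Then $c(\mathfrak{s}_j)^2 = \sigma(X)$, so the Dirac operator has index zero. We have $d(\mathfrak{s}_j) = -2$ on $X$ and $d(\mathfrak{s}_j) = -1$ on $M$.

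\begin{lemma}\label{lem:finite}
Given a compact set of metrics $g$ on $X$ or $M$, for all sufficiently large $j$ the parameters $(g,0)$ are positive for $\mathfrak{s}_j$ and admit no solutions.
\end{lemma}
\begin{proof}
The number $T \cdot [\omega_g]$ has a positive lower bound, so $c(\mathfrak{s}_j) \cdot [\omega_g] \to -\infty$ uniformly. This gives positivity. A solution satisfies $2\pi |c(\mathfrak{s}_j) \cdot [\omega_g]| \le \| F_A^+ \|_{L^2}$, and the Weitzenb\"ock formula bounds the right hand side independently of $j$.
\end{proof}

\subsection{An invariant valued in framed cobordism}\label{sec:framed}

Let $\mathcal{P}_j$ be the space of positive parameters for $(X,\mathfrak{s}_j)$ that admit no solutions. It is non-empty and path connected, since $d(\mathfrak{s}_j) = -2$. A based map $S^k \to \mathcal{P}_j$ extends to a generic family of positive parameters over $D^{k+1}$, whose moduli space $\mathcal{M}$ is a closed $(k-1)$-manifold. Since $b_1(X) = 0$, the solutions in Coulomb gauge form a circle bundle over $\mathcal{M}$. Let $\mathcal{L}$ be the associated line bundle. Deforming away the zeroth order terms of the linearised equations gives a stable isomorphism
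\begin{equation}\label{equ:tm}
T\mathcal{M} \cong TD^{k+1} + ind(D) \otimes \mathcal{L} - H^0(X) - H^+(X),
\end{equation}
where $ind(D)$ is the index bundle of a family of reference Dirac operators over $D^{k+1}$. The last two terms are trivialised by $1$ and $\omega_g$. The virtual complex bundle $ind(D)$ has rank zero and a contractible base, so it has a stable isomorphism to the zero bundle, unique up to homotopy. Thus $\mathcal{M}$ is stably framed. The same construction applies to homotopies and is additive under concatenation, so we obtain a homomorphism $\pi_k(\mathcal{P}_j) \to \Omega^{fr}_{k-1} \cong \pi^s_{k-1}$. Composing with an orbit map of the identity component of $Diff(X)$ gives
\[
SW^{fr}_j : \pi_k(Diff(X)) \to \pi^s_{k-1}, \qquad k \ge 1.
\]
Equivalently, let $E_\lambda \to S^{k+1}$ be the bundle with clutching function $\lambda$ and choose a generic positive parameter with no solutions over the base point. Then $SW^{fr}_j(\lambda)$ is the class of the moduli space, framed using any trivialisation of $ind(D)$ away from the base point. For $k=1$ it is an integer whose parity is $SW(E_\lambda,\mathfrak{s}_j)$. By Lemma \ref{lem:finite}, we obtain a homomorphism to the direct sum
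\[
\Phi_k = (SW^{fr}_j)_{j} : \pi_k(Diff(X)) \to \bigoplus_{j \ge 1} \pi^s_{k-1}.
\]

Let $\lambda \in \pi_1(Diff(X)) = \pi_2(BDiff(X))$. Since $H^1(X) = H^3(S^2) = 0$, the structure $\mathfrak{s}_j$ extends to the vertical tangent bundle of $E_\lambda$, uniquely up to a line bundle pulled back from $S^2$. Set
\[
\iota_j(\lambda) = \langle c_1(ind(D)), [S^2] \rangle.
\]
This does not depend on the extension because $ind(D)$ has rank zero, and it is additive in $\lambda$. For $\alpha \in \pi_{k+1}(S^2)$, let $[\alpha] \in \pi^s_{k-1}$ be its stabilisation and let $\lambda \circ \alpha \in \pi_k(Diff(X))$ be the clutching function of $\alpha^* E_\lambda$.

\begin{proposition}\label{prop:comp}
If $\iota_j(\lambda) = 0$, then $SW^{fr}_j(\lambda \circ \alpha) = \pm SW^{fr}_j(\lambda) \cdot [\alpha]$.
\end{proposition}
\begin{proof}
By assumption, $ind(D)$ can be trivialised over the whole of $S^2$. The moduli space of $E_\lambda$ is a finite set of signed points $x$, lying over points $b_x \in S^2$ distinct from the base point. We may assume these are regular values of $\alpha$. The pulled back parameter is then regular and its moduli space is $\coprod_x \alpha^{-1}(b_x)$. Frame it using the pulled back trivialisation of $ind(D)$. Along $\alpha^{-1}(b_x)$, the solution, the fibrewise linearised equations and the trivialisation are all constant. So (\ref{equ:tm}) is the framing induced by a fixed frame of $T_{b_x}S^2$, whose orientation is given by the sign of $x$. By the Pontryagin--Thom construction this framed manifold represents $[\alpha]$ times that sign, up to an overall sign convention.
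\end{proof}

\subsection{Surgery along a family of circles}

Let $\gamma \subset Z$ be a framed circle on which some class in $H^1(Z;\mathbb{Z})$ takes the value $1$. Write $N_1 = S^1 \times D^3$ for its tubular neighbourhood, $Z_0 = Z \setminus int(N_1)$ and $N_2 = D^2 \times S^2$. Surgery on $\gamma$ gives $Z_\gamma = Z_0 \cup N_2$. The assumption on $\gamma$ gives isomorphisms $H^2(Z) \cong H^2(Z_0,\partial Z_0) \cong H^2(Z_\gamma)$, by which we identify intersection forms, forward cones and spin$^c$-structures. Both $b_1$ and $d(\mathfrak{s})$ drop by one.

The group $G = S(O(2) \times O(3))$ acts on $N_1$ and on $N_2$. If a family $E \to B$ contains a subbundle with fibre $N_1$ and structure group $G$, then fibrewise surgery gives a family $E_\gamma$ with fibre $Z_\gamma$.

Give $N_1$ the spin structure whose restriction to the boundary extends over $N_2$. Relative to it, a spin$^c$-connection on $N_1$ is a connection on a line bundle. Let $hol \in U(1)$ be its holonomy around $\gamma$. Then $hol^2$ is the holonomy of the determinant line. Reversing $\gamma$ inverts $hol$, and changing to the other framing of $\gamma$ replaces $hol$ by $-hol$. Let $U \to B$ be the bundle of groups with fibre $U(1)$ on which the elements of $G$ that reverse $\gamma$ act by inversion. Then we have a map $hol : \mathcal{M} \to U$ over $B$.

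\begin{proposition}\label{prop:surgery}
Suppose $B$ is closed and $d(\mathfrak{s}) + \dim B = 1$ on $Z$. Then $SW(E_\gamma,\mathfrak{s})$ is the mod $2$ intersection number of $hol : \mathcal{M} \to U$ with the section $1$.
\end{proposition}

Formulas of this kind are due to Ozsv\'ath--Szab\'o \cite{os} for a single manifold and to Qiu \cite{qiu} for families with $b_1 = 1$. We need $b_+ = 1$, $b_1 = 2$ and monodromy that reverses $\gamma$, so we give a proof. We use the standard linear theory on manifolds with cylindrical ends \cite{lm}, \cite[Chapter 3]{don}.

\begin{proof}
Give $N_1,N_2$ $G$-invariant metrics of positive scalar curvature that are cylindrical near the boundary, with the same product metric on $S^1 \times S^2$. Extend these over the family of manifolds $Z_0$. Let
\[
Z_i(L) = Z_0 \cup ([0,L] \times S^1 \times S^2) \cup N_i,
\]
and let $\widehat{Z}, \widehat{N}_i$ be obtained from $Z_0, N_i$ by attaching half-infinite cylinders. Let $t$ be the coordinate along the neck, extended by $0$ over $Z_0$ and by a constant over $N_i$. Thus $t \to -\infty$ on the end of $\widehat{N}_i$. Fix $p > 4$ and small constants $0 < \delta < \delta'$, and write $L^p_{l,\delta}$ for the Sobolev space with weight $e^{\delta t}$. Working locally over $B$, write $A = A_0 + ia$, where $A_0$ is the spin connection outside $Z_0$.

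{\em Step 1: the perturbation.} Choose fibrewise closed $2$-forms $\Omega$ supported in the interior of $Z_0$, such that $y = [\Omega] - 2\pi c(\mathfrak{s})$ lies in the forward cone and $y^2 \ge 1$. Take $\nu = \Omega^+ + \nu'$, where $\nu'$ is supported in the interior of $Z_0$ and $\| \nu' \|_{L^2} < 1$. Since $y \cdot [\omega_g] \ge 1$ for every metric, this parameter is positive on $Z_i(L)$ for all $L$.

We compare three sets of gauge equivalence classes, each taken over all of $B$. Let $P_1(L)$ consist of the solutions on $Z_1(L)$ with $hol = 1$. After a gauge transformation, this condition is the equation $\int_\gamma a = 0$. Let $P_2(L)$ consist of all solutions on $Z_2(L)$. Let $P$ consist of the solutions on $\widehat{Z}$ with $(a,\phi) \in L^p_{1,\delta}$. There are no reducibles in $P$: for a reducible, $\Omega - iF_A$ would have self-dual part $-\nu'$, giving $y^2 \le \| \nu' \|^2 < 1$.

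Near $x = (b,a_x,\phi_x) \in P$ we fix the gauge by the equation
\begin{equation}\label{equ:gauge}
d^*a = \chi \cdot {\rm Im} \int_{Z_0} \langle \phi , \phi_x \rangle,
\end{equation}
where $\chi \ge 0$ is a bump function on $Z_0$. Integrating shows that both sides of (\ref{equ:gauge}) vanish, so this is the Coulomb gauge together with a choice of phase. The linearisation of (\ref{equ:gauge}) maps the infinitesimal gauge transformations $L^p_{2,\delta} \oplus \mathbb{R}$ isomorphically onto $L^p_{0,\delta}$. The usual Sard--Smale argument, using unique continuation, shows that for generic $\nu'$ the linearisation $\mathcal{D}_x$ of the gauge-fixed equations is surjective at each $x \in P$. Here the domain of $\mathcal{D}_x$ includes $T_bB$.

{\em Step 2: the caps.} On $\widehat{N}_i$ consider the operator $D_{A_0} \oplus (d^* + d^+)$ from $L^p_{1,\delta}$ to $L^p_{0,\delta}$, augmented by $a \mapsto \int_\gamma a$ when $i=1$. We claim it is invertible. For the Dirac operator this follows from positive scalar curvature. The cokernel of $d^* + d^+$ consists of decaying harmonic functions and decaying self-dual harmonic forms. It is zero since the intersection form of $N_i$ is zero. An element of the kernel converges on the end to a harmonic $1$-form on $S^1 \times S^2$ plus a multiple of $dt$. By Stokes' theorem the multiple is zero and the element is closed. If it is exact, then it is the differential of a bounded harmonic function and so vanishes. Hence the kernel injects into $H^1(N_i;\mathbb{R})$. It is therefore zero for $i=2$, and for $i=1$ it is spanned by the parallel $1$-form along $S^1$. This proves the claim, which holds equally for $\delta'$.

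By additivity of the index, $\mathcal{D}_x$ has the same index as the corresponding operator on $Z_2(L)$, namely zero. So $\mathcal{D}_x$ is invertible and $P$ is discrete.

{\em Step 3: compactness.} Consider an element of $P_i(L)$. In this step constants are independent of $L$. The maximum principle gives $|\phi| \le C$. Outside $Z_0$ the perturbation vanishes and the scalar curvature is positive, so $(\Delta + \kappa^2)|\phi|^2 \le 0$ there, for some $\kappa > 0$. Comparison with $\cosh(\kappa(L-t))$ gives $|\phi|^2 \le Ce^{-\kappa t}$. The curvature equation then gives $|d^+a| \le Ce^{-\kappa t}$. We assume $\delta' < \kappa/2$.

Choose loops $\gamma_1, \dots ,\gamma_r$ in $Z_0$ which together with $\gamma$ form a basis of $H_1(Z)$. After a gauge transformation, $d^*a = 0$, the periods $\int_{\gamma_l} a$ lie in $[0,2\pi]$, and $\int_\gamma a = 0$ if $i=1$. On $\widehat{Z}$, the operator sending $a \in L^p_{1,\delta'}$ to $d^*a$, $d^+a$ and its periods is Fredholm and injective, so it is bounded below. Patch this estimate with that of Step 2, using cutoff functions with derivative $O(1/L)$. For large $L$ we get $\| a \|_{L^p_{1,\delta'}} \le C$. The Dirac equation gives the same bound for $\phi$.

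Consequently any sequence in $P_i(L)$ with $L \to \infty$ has a subsequence converging smoothly on compact subsets of $\widehat{Z}$ to some $x \in P$. Let $x_L$ be obtained by cutting off $(a_x,\phi_x)$ over $L-2 \le t \le L-1$. Since $\delta < \delta'$, the $L^p_{1,\delta}$-distance from the subsequence to $x_L$ tends to zero. The same estimates on $\widehat{Z}$ show that $P$ is compact, hence finite.

{\em Step 4: gluing.} For $x \in P$, the configuration $x_L$ solves the gauge-fixed equations for $P_i(L)$ up to an error that tends to zero in $L^p_{0,\delta}$. The inverses of $\mathcal{D}_x$ and of the operator in Step 2 patch together, so the linearisation at $x_L$ has an inverse bounded uniformly in $L$. The weight is at least $1$ on $Z_i(L)$, so the non-linear terms satisfy uniform quadratic estimates. By the implicit function theorem, a ball about $x_L$ of radius independent of $L$ contains exactly one solution, and it is cut out transversally. This defines a map $P \to P_i(L)$ for large $L$. It is injective, since the glued solutions converge to $x$ on compact sets. It is surjective by Step 3, since a constant gauge transformation close to $1$ achieves (\ref{equ:gauge}).

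Thus $\# P_1(L) = \# P = \# P_2(L)$. Modulo $2$, the first number is the stated intersection number and the last is $SW(E_\gamma,\mathfrak{s})$.
\end{proof}

\section{Diffeomorphisms of $X \# (S^1 \times S^3)$}\label{sec:first}

For a knot $K \subset S^3$ and an integer $m$, let $Z(K,m) = S^1 \times S^3_m(K)$, where $S^1 = \mathbb{R}/\mathbb{Z}$ has coordinate $s$. Let $\mu$ be a meridian of $K$. The framings $\epsilon = 0,1$ of $\mu$ in $S^3$ induce the two framings of $\gamma = \{0\} \times \mu$. Denote the results of surgery on $\gamma$ by $Z(K,m)^\epsilon$. We will use the connected sums of torus knots
\[
K_j = T(2,4j+1) \# T(2,-4j-1).
\]

\begin{proposition}\label{prop:standard}
For all $j \ge 0$ and $\epsilon = 0,1$, the manifold $Z(K_j,0)^\epsilon$ is diffeomorphic to $(S^2 \times S^2) \# (S^1 \times S^3)$.
\end{proposition}

For $\epsilon = 1$ these are Scharlemann manifolds. The corresponding statement for the trefoil is due to Akbulut \cite{ak1}, and general knots are treated by Tange \cite{tan} and Akbulut \cite{ak2}. For the knots $K_j$ we give a short direct proof. Like Tange, we change the knot by torus surgeries. We use the following analogue of Gompf's fishtail lemma \cite{gom}, which rests on the relation between torus surgery and Gluck twists \cite{iwa}.

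\begin{lemma}\label{lem:twist}
Let $C$ be a $4$-manifold with boundary $T^2 \times S^1$. Suppose that $\{ x_0 \} \times S^1$ bounds an embedded disc in $C$ whose normal framing is the product framing. Then for every smooth map $u : T^2 \to S^1$, the diffeomorphism $(x,z) \mapsto (x,u(x)^2 z)$ of $\partial C$ extends over $C$.
\end{lemma}
\begin{proof}
We may assume $u = 1$ near $x_0$. Let $V$ be the union of a collar of $\partial C$ and the $2$-handle given by the disc. The other boundary component of $V$ is $\partial(T_0 \times D^2)$, where $T_0$ is $T^2$ minus a disc about $x_0$. The diffeomorphism extends over $V$, as a product on the collar and by the identity on the handle. On $\partial(T_0 \times D^2)$ it is $\psi_u^2$, where $\psi_u(x,z) = (x,u(x)z)$. It suffices to show that $\psi_u^2$ is isotopic to the identity.

The isotopy class of $\psi_u$ depends only on the homotopy class of $u|_{T_0}$, and does so multiplicatively. The group $[T_0,S^1]$ is generated by maps that equal $1$ outside a band $J \times [0,1]$, where $J$ is a properly embedded arc, and that wind once across the band. For such a map, $\psi_u$ is the twist on $\partial(J \times D^2) \times [0,1] = S^2 \times [0,1]$ defined by the generator of $\pi_1(SO(3)) = \mathbb{Z}_2$. Its square is isotopic to the identity.
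\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:standard}]
Let $c \subset S^3$ bound a disc that meets $K$ transversally in two points and misses $\mu$. Suppose the framed knot $(K',m')$ is obtained from $(K,m)$ by $2j$ full twists along this disc, of either sign. We claim that $Z(K',m')^\epsilon \cong Z(K,m)^\epsilon$. The former is obtained from the latter by surgery on the torus $S^1 \times c$, which adds $\pm 2j$ times the Seifert longitude $\ell$ of $c$ to the meridian of $c$. By Lemma \ref{lem:twist}, it is enough to find a disc with the product framing, bounded by $\{1/2\} \times \ell$, in the exterior of this torus.

Write the neighbourhood of $\gamma$ as $S^1 \times D^3$ with $D^3 = [-s_0,s_0] \times D^2$. After surgery, the circles $\{\pm s_0\} \times \mu$ bound disjoint discs $\Delta_\pm = D^2 \times \{ (\pm s_0,0) \}$ in $D^2 \times \partial D^3$. The map $s \mapsto -s$ extends over $D^2 \times \partial D^3$, reverses orientation and exchanges the two discs. Hence their normal Euler numbers, relative to the $0$-framing of $\mu$, have sum zero.

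The disc bounded by $c$ gives a pair of pants $\Pi$ in the level $s = 1/2$, whose boundary consists of $\ell$ and two meridians $\mu_\pm$ of $K$. Slide $\mu_\pm$ along $K$ to $\mu$ while $s$ runs from $1/2$ to $\pm s_0$, using the two different arcs of $S^1 \setminus (-s_0,s_0)$. This traces out two disjoint annuli. Together with $\Pi$ and $\Delta_\pm$, they form an embedded disc bounded by $\{1/2\} \times \ell$ in the exterior of $S^1 \times c$. The normal vector to $\Pi$ in its level gives the product framing along $\ell$ and the $0$-framing along $\mu_\pm$. It extends over the annuli, so the relative Euler number of the disc is zero. This proves the claim.

The framed knot $(K_j,0)$ is obtained from $(K_0,0)$ by $2j$ right-handed twists in the first summand and $2j$ left-handed twists in the second, since these change the framing by $8j$ and $-8j$. It remains to consider the unknot $K_0$. The manifold $Z(K_0,0)^\epsilon$ is the double of the trace of $\epsilon$-framed surgery on $S^1 \times \{pt\} \subset S^1 \times S^2$. For either $\epsilon$ this trace is $S^2 \times D^2$ minus an open ball, and its double is $(S^2 \times S^2) \# (S^1 \times S^3)$.
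\end{proof}

\begin{proposition}\label{prop:f}
Let $\gamma_0 \subset M$ be an embedded circle generating $\pi_1(M)$. For all sufficiently large $j$ there is a diffeomorphism $f_j$ of $M$ that is the identity near $\gamma_0$, acts trivially on $H^2(M)$ and satisfies $SW(E(f_j),\mathfrak{s}_j) = 1$.
\end{proposition}
\begin{proof}
Let $Y = S^3_0(K_j)$ and $Z = (S^1 \times Y) \# n\overline{\mathbb{CP}^2}$. The knot $K_j$ is fibred of genus $4j$. So $Z$ is symplectic \cite{thu}, with canonical class $(8j-2)[S^1 \times \mu] + \sum e_i$, where $S^1 \times \mu$ is oriented to have positive area. The class of this torus is primitive and has square zero. Diffeomorphisms of $S^2 \times S^2$ act transitively on such classes. Hence Proposition \ref{prop:standard} identifies each of the two surgeries of $Z$ along $\gamma$ with $M$, in such a way that $[S^1 \times \mu]$ becomes $T$. The forward cones correspond, and by (\ref{equ:sj}) the canonical spin$^c$-structure becomes $\mathfrak{s}_j$.

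The oriented knot $K_j$ is isotopic to its mirror image. So there is an orientation reversing diffeomorphism of its exterior which preserves the longitude coordinate on the boundary and reflects the meridian coordinate. It extends to a diffeomorphism $r$ of $Y$, given on the surgery solid torus $S^1 \times D^2$ by $r(\theta,w) = (-\theta,w)$. We take $\mu$ to be the core of this solid torus. Set $R(s,x) = (-s,r(x))$. After an isotopy away from $\gamma$, $R$ is the identity on a ball and so extends to $Z$. It preserves the orientation of $Z$ and the classes $[S^1 \times \mu]$, $e_i$, so it acts trivially on $H^2(Z)$.

Near $\gamma$ we have $R(\theta,s,w) = (-\theta,-s,w)$, which is an element of $G$. In the other framing, with coordinate $w' = e^{i\theta}w$, we have $R(\theta,s,w') = (-\theta,-s,e^{-2i\theta}w')$. The loop of rotations $e^{-2i\theta}$ is contractible in $SO(3)$, so here too $R$ acts by an element of $G$ after an isotopy that is stationary on $\gamma$. Thus we can do fibrewise surgery on $E(R)$ with either framing. We get two families $E^0,E^1$ over $S^1$ with fibre $M$.

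Since $R$ reverses $\gamma$, the bundle $U \to S^1$ is a Klein bottle. Let $\mathcal{M}$ be the moduli space of $E(R)$ and define $hol$ using the first framing. By Proposition \ref{prop:surgery}, the sum $SW(E^0,\mathfrak{s}_j) + SW(E^1,\mathfrak{s}_j)$ is the intersection number of $hol : \mathcal{M} \to U$ with the union of the sections $1$ and $-1$. These sections are disjoint and each has a M\"obius band neighbourhood. Comparing intersection numbers shows that their sum in $H_1(U;\mathbb{Z}_2)$ is the class of a fibre. The intersection number of $\mathcal{M}$ with a fibre is the ordinary Seiberg--Witten invariant of $Z$, which is odd by Taubes' theorem. So the monodromy $f$ of one of $E^0,E^1$ has $SW(E(f),\mathfrak{s}_j) = 1$.

Fix diffeomorphisms $\rho,\tau$ of $M$ supported in the summand $S^1 \times S^3$, where $\rho$ inverts $\pi_1(M)$ and $\tau$ is the twist along $\{pt\} \times S^3$. Homotopic circles in a $4$-manifold are isotopic, and $\tau$ exchanges the two framings of $\gamma_0$. So for some $h \in \{ id, \rho, \tau, \rho\tau \}$, the map $hf$ is isotopic to a diffeomorphism $f_j$ which is the identity near $\gamma_0$. By Lemma \ref{lem:finite}, $SW(E(h),\mathfrak{s}_j) = 0$ for all four choices of $h$ once $j$ is large.
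\end{proof}

\section{Bundles over the $2$-sphere}\label{sec:second}

In this section we do surgery on $\gamma_0$. Diffeomorphisms obtained from loops of circles are studied in \cite{bg}. The passage from a torus to a sphere by trivialising one monodromy is similar to the commutator construction of \cite{ar}.

Let $\mathcal{C}$ be the space of smooth maps $S^1 \to M$ in the homotopy class $1 \in \pi_1(M) = \mathbb{Z}$, and let $\mathcal{E} \subset \mathcal{C}$ be the subspace of embeddings. Surgery on any element of $\mathcal{E}$, with either framing, gives $X$. Represent $F$ and $T$ by factor spheres in $M$ meeting in one point, which we take to lie on the equator of both. In the product neighbourhood $F \times D^2$, fix a properly embedded arc which misses the neighbourhood of $T$ and projects onto half a great circle joining the poles. We require that it lies in $F$ except near the poles, and that near its ends it lies in the normal discs over the poles. Call $\gamma \in \mathcal{E}$ {\em $F$-standard} if it meets $F \times D^2$ in exactly this arc, with a fixed parametrisation. Rotating $F \times D^2$ once about the polar axis then defines a loop $\ell_F(\gamma)$ in $\mathcal{E}$, which sweeps out the homology class $\pm F$. Define $T$-standard circles and the loops $\ell_T(\gamma)$ in the same way.

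\begin{lemma}\label{lem:trivial}
Fibrewise surgery along $\ell_F(\gamma)$ gives the trivial $X$-bundle over $S^1$.
\end{lemma}
\begin{proof}
The complement of $F \times D^2$ has fundamental group $\mathbb{Z}$, so the space of $F$-standard circles is connected. It therefore suffices to treat one such circle. Let $S^1$ act on $S^2 \times S^2$ by rotating the first factor. Remove small balls about $(\text{north pole},y)$ and $(\text{south pole},y)$, away from $F \times D^2$, and identify their boundaries by reflection in the equator of the first factor. Then blow up $n$ fixed points. This gives a circle action on $M$, and there is an $F$-standard circle $\gamma_0$ that lies in the fixed set outside $F \times D^2$. The loop $\ell_F(\gamma_0)$ is the orbit of $\gamma_0$, so the action identifies it with the constant family of circles. A trivialisation of the normal bundle differs from a constant one by a map $S^1 \times \gamma_0 \to SO(3)$. Such a map is homotopic to a product of maps of the two variables separately. The first factor extends over $D^2 \times S^2$ and the second is constant along the base, so the surgered bundle is trivial.
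\end{proof}

By transversality, a generic map from a surface to $\mathcal{C}$ lands in $\mathcal{E}$ except at finitely many points. At these points it crosses transversally the codimension two stratum $\mathcal{I}$ of immersions having exactly one double point, with distinct tangent lines.

\begin{lemma}\label{lem:meridian}
Every meridian of $\mathcal{I}$ is freely homotopic in $\mathcal{E}$ to the boundary of a map from a punctured torus to $\mathcal{E}$, whose restrictions to the two generating circles are of the form $\ell_F(\gamma)$ and $\ell_T(\gamma)$.
\end{lemma}
\begin{proof}
The double point divides an element of $\mathcal{I}$ into two loops, with classes $m, 1-m \in \pi_1(M)$. Homotopic embeddings of a graph in a $4$-manifold are isotopic, so the unordered pair $\{m,1-m\}$ determines the component of $\mathcal{I}$. It therefore determines the meridian up to free homotopy and orientation.

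Let $\gamma$ be both $F$-standard and $T$-standard. Rotating the two arcs independently gives a map $T^2 \to \mathcal{C}$. The arcs can only meet at the point $F \cap T$, and they do so transversally for exactly one pair of angles. Removing a disc about this pair gives a punctured torus in $\mathcal{E}$ bounded by a meridian of $\mathcal{I}$. The two remaining arcs of $\gamma$ may wind around $S^1 \times S^3$ any numbers of times with sum $1$. So every $m$ occurs.
\end{proof}

\begin{proposition}\label{prop:loop}
For all sufficiently large $j$ there is $\lambda_j \in \pi_1(Diff(X))$ such that $SW^{fr}_j(\lambda_j)$ is odd.
\end{proposition}
\begin{proof}
Let $\gamma_0$ be $F$-standard, let $f = f_j$ be as in Proposition \ref{prop:f} and let $\ell = \ell_F(\gamma_0)$. The loops $\ell$ and $f \circ \ell$ keep a point of $\gamma_0$ fixed, so they define elements of $\pi_1(\Omega M,\gamma_0) \cong \pi_2(M)$. These have the same image in $H_2(M)$. Since $\pi_1(M) = \mathbb{Z}$, the Hurewicz map has kernel $(1-z)\pi_2(M)$, where $z$ is the generator. This is also the image of the boundary map for the evaluation fibration $\mathcal{C} \to M$. So $\ell$ and $f \circ \ell$ are homotopic as based loops in $\mathcal{C}$.

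Such a homotopy gives a family of maps of the circle into the fibres of $E(f) \times S^1 \to S^1 \times S^1$. It equals $\gamma_0$ over $S^1 \times \{0\}$ and $\ell$ over $\{0\} \times S^1$. Choose a generic positive parameter for $E(f)$. Its moduli space consists of an odd number of points $x$, lying over points $b_x \in S^1$. Perturb the family of circles, relative to the two coordinate circles, so that it is generic and its singular members avoid the curves $\{b_x\} \times S^1$. Replace a small disc about each singular member by the punctured torus of Lemma \ref{lem:meridian}. We obtain a closed oriented surface $\Sigma$, a family $E \to \Sigma$ pulled back from $E(f)$, and a family $\gamma$ of embedded parametrised circles in its fibres.

The normal bundle of these circles is an $SO(3)$-bundle over $\Sigma \times S^1$, so it is determined by $w_2$. The group $H_1(\Sigma)$ is generated by $S^1 \times \{0\}$ and by curves carrying loops of the form $\ell_F$ or $\ell_T$. For each such curve $C$, $w_2$ vanishes on $C \times S^1$, because $f$ is the identity near $\gamma_0$ and $F^2 = T^2 = 0$. Hence the normal bundle is pulled back from $\Sigma$. Fibrewise surgery is therefore defined and gives an $X$-bundle $E_\gamma \to \Sigma$.

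For the pulled back parameter, the moduli space of $E$ is the union of the circles $\{x\} \times S^1$. Along each of them the connection is constant, while $\gamma$ sweeps out the class $\pm F$. So $hol^2$ has degree $\pm c(\mathfrak{s}_j) \cdot F = \mp(8j-2)$, and $hol$ has odd degree. Proposition \ref{prop:surgery} gives $SW(E_\gamma,\mathfrak{s}_j) = 1$.

By Lemma \ref{lem:trivial}, $E_\gamma$ is trivial over $\{0\} \times S^1$ and over one generating circle of each added punctured torus. Surgery on these disjoint curves turns $\Sigma$ into $S^2$, and $E_\gamma$ extends over the trace of the surgery. So $E_\gamma$ is cobordant to a family $E_{\lambda_j} \to S^2$, and $SW(E_{\lambda_j},\mathfrak{s}_j) = 1$.
\end{proof}

\section{Non-finitely generated homotopy groups}\label{sec:main}

\begin{theorem}\label{thm:image}
If $k$ is admissible, then the image of
\[
\Phi_k : \pi_k(Diff(X)) \to \bigoplus_{j \ge 1} \pi^s_{k-1}
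\]
is not finitely generated.
\end{theorem}
\begin{proof}
We first correct the loops $\lambda_j$ so that Proposition \ref{prop:comp} applies. Let $\lambda \in \pi_1(Diff(X))$. Extend $\mathfrak{s}_1$ and $T$ to $E_\lambda$. This determines extensions of all the $\mathfrak{s}_j$, whose Chern classes $\widetilde{c}_j$ depend affinely on $j$. By the families index theorem,
\[
\iota_j(\lambda) = \frac{1}{48} \int_{E_\lambda} \left( \widetilde{c}_j^{\,3} - \widetilde{c}_j \, p_1 \right),
\]
where $p_1$ is the Pontryagin class of the vertical tangent bundle. This is a polynomial in $j$ of degree at most $3$. So every $\iota_j$ vanishes on the kernel of
\[
\iota = (\iota_1,\iota_2,\iota_3,\iota_4) : \pi_1(Diff(X)) \to \mathbb{Z}^4.
\]
The subgroup of $\mathbb{Z}^4$ generated by all the $\iota(\lambda_j)$ is generated by those with $j$ in some finite set $J$. Subtracting from $\lambda_j$ a combination of the $\lambda_i$ with $i \in J$, we obtain $\lambda'_j \in \ker(\iota)$. By Lemma \ref{lem:finite}, $SW^{fr}_j(\lambda_i) = 0$ for all $i \in J$ once $j$ is large. So $SW^{fr}_j(\lambda'_j)$ is odd for all large $j$.

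Choose $\alpha \in \pi_{k+1}(S^2)$ with $[\alpha] \neq 0$. If $k = 1$, then $[\alpha]$ has infinite order. If $k \ge 2$, then $\alpha$ factors through the Hopf map, so $[\alpha]$ is a multiple of $\eta \in \pi^s_1$ and has order $2$. In either case, Proposition \ref{prop:comp} shows that $SW^{fr}_j(\lambda'_j \circ \alpha) \neq 0$ for all large $j$. A finitely generated subgroup of a direct sum has non-zero projection to only finitely many summands, so the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The first statement follows from Theorem \ref{thm:image}. The identity map and the Hopf map show that $1$ and $2$ are admissible. For each $r \ge 0$, Adams constructed an element $\mu_{8r+1} \in \pi^s_{8r+1}$, with $\mu_1 = \eta$, such that $\eta\mu_{8r+1}$ and $\eta^2\mu_{8r+1}$ are non-zero \cite[\textsection 12]{ada}. These elements can be chosen to desuspend to $\pi_{8r+4}(S^3)$ \cite{cur,mah}. Composing with the Hopf map $S^3 \to S^2$ shows that $\eta\mu_{8r+1}$, and hence also $\eta^2\mu_{8r+1}$, desuspends to $S^2$. Thus $8r+3$ and $8r+4$ are admissible.
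\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spaces}]
Here $X = S^2 \times S^2$ and $c(\mathfrak{s}_j) = -(8j-2)T$. So $(g,0)$ is a positive parameter for every metric $g$ and every $j$. Since $\pi_k(\mathcal{S})$ is abelian, it suffices in each case to show that the image of $\pi_k(Diff(X))$ under an orbit map is not finitely generated.

Consider case (1). If $g$ has positive scalar curvature, then $(g,0) \in \mathcal{P}_j$ by the Weitzenb\"ock formula. So the orbit map used to define $SW^{fr}_j$ can be chosen to factor through $\mathcal{S}$. Hence $\Phi_k$ vanishes on the kernel of $\pi_k(Diff(X)) \to \pi_k(\mathcal{S})$, and Theorem \ref{thm:image} applies.

In case (2), Moser's theorem shows that the orbit map is a fibration. Each component of its fibre is homotopy equivalent to $SO(3) \times SO(3)$, by Gromov \cite{gro}. So the kernel of $\pi_k(Diff(X)) \to \pi_k(\mathcal{S})$ is finitely generated, and Theorem \ref{thm:main} applies.

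In case (3), suppose that $\lambda$ maps to zero in $\pi_k(\mathcal{S})$. Then $E_\lambda$ contains a family of parametrised spheres, which by symmetry we may take to be in the class $F$. Since $Map(S^2,SO(2)) \simeq SO(2)$, their tubular neighbourhoods form a bundle with fibre $D^2 \times S^2$ and structure group $SO(2)$. Choose fibrewise metrics that contain a product cylinder $[0,L] \times S^1 \times S^2$ around the spheres and are otherwise independent of $L$. The cylinder has positive scalar curvature, so for any unperturbed solution the Weitzenb\"ock formula bounds $\| F_A^+ \|_{L^2}$ independently of $L$. As $c(\mathfrak{s}_j)^2 = 0$, we have $\| F_A \|^2_{L^2} = 2\| F_A^+ \|^2_{L^2}$. On the other hand $c(\mathfrak{s}_j) \cdot F \neq 0$, so integrating over the spheres in the cylinder gives $\| F_A \|^2_{L^2} \ge CL$ with $C > 0$. For large $L$ there are therefore no solutions. So $\Phi_k(\lambda) = 0$, and Theorem \ref{thm:image} applies once more.
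\end{proof}

\end{document}
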